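\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\p{\partial}
\def\e{\varepsilon}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\O{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
\newcommand{\norm}[1]{\left\|#1 \right\|}

\title[The optimal exponent in data assimilation]{The optimal H\"older exponent in data assimilation for parabolic equations without boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the reconstruction of a solution to the heat equation with bounded lower order terms from its values in a subdomain, when neither the initial nor the lateral boundary data is known. The problem is conditionally H\"older stable, and the H\"older exponent sets the convergence order of the finite element methods designed for it. We determine this exponent for arbitrary Lipschitz domains in every dimension $d \ge 2$. It is the viscosity solution of a Dirichlet problem for an explicit degenerate elliptic operator, the sum of the normalized infinity Laplacian and the smallest eigenvalue of the Hessian. Stability holds with every smaller exponent, uniformly in the lower order terms, and for a generic smooth real potential it fails with every larger one. The same proof gives the exponent of the stationary problem, which in the plane is the harmonic measure. A fully discrete finite element method converges at every order below the exponent, and for a generic potential no method has a better order with respect to noise.
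\end{abstract}
\maketitle

\section{Introduction}

The convergence order of a finite element method for a well-posed parabolic problem is decided by the degree of the polynomials and the smoothness of the solution, see for example \cite{Thomee}. When the initial and boundary data are replaced by measurements, as in data assimilation, a third quantity enters. This is the modulus of continuity with which the measurements determine the solution.

Burman and Oksanen \cite{BO} distinguished two such problems for the heat equation. If the lateral boundary data is known, the state at positive times depends on the measurements in a Lipschitz manner, and Burman, Ish-Horowicz and Oksanen \cite{BIO} gave a fully discrete method of first order. If it is not known, as in a model of a limited region, the stability is of H\"older type with some exponent $\alpha$, and the method of \cite{BO} converges at order $\alpha$. The exponent comes from a Carleman estimate, and its value is left unspecified. The purpose of the present paper is to find it.

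Let $d \ge 2$, and let $\omega$ and $\Omega$ be non-empty, bounded, open subsets of $\R^d$ with Lipschitz boundaries. We assume that $\Omega$ is connected and that $\overline \omega \subset \Omega$. Writing $Q = (0,T) \times \Omega$, the problem is to recover $u$ from
\begin{equation}\label{problem}
Pu := \p_t u - \Delta u + b \cdot \nabla u + V u = f \quad \text{in } Q,
\qquad u = q \quad \text{in } (0,T) \times \omega.
\end{equation}
Here $b$ and $V$ are real and bounded, and they may depend on $t$ and $x$. Such terms appear, for instance, in the equation for the difference of two solutions to a semilinear model. Let $\norm{\cdot}_\omega$ be the norm of $L^2((0,T) \times \omega)$, and measure the size of the data by
\[
\D(u) = \norm{u}_\omega + \norm{Pu}_{L^2(0,T;H^{-1}(\Omega))}.
\]
Given $0 < T_1 < T_2 < T$ and a non-empty open set $B$ with $\overline B \subset \Omega$, we ask for which $\alpha$ the estimate
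\begin{equation}\label{holder}
\norm{u}_{L^2(T_1,T_2;H^1(B))} \le C\, \D(u)^\alpha \left( \norm{u}_{L^2(Q)} + \D(u) \right)^{1-\alpha}
\end{equation}
holds on $L^2(0,T;H^1(\Omega)) \cap H^1(0,T;H^{-1}(\Omega))$.

The answer is given by the viscosity solution $\kappa$ of the Dirichlet problem
\begin{equation}\label{bellman}
\begin{gathered}
D^2 \kappa(\nu,\nu) + \min_{|e| = 1} D^2 \kappa(e,e) = 0 \quad \text{in } \Omega \setminus \overline \omega,
\qquad \nu = \frac{\nabla \kappa}{|\nabla \kappa|},
\\
\kappa = 1 \quad \text{on } \overline \omega, \qquad \kappa = 0 \quad \text{on } \p\Omega.
\end{gathered}
\end{equation}
Write $\kappa_B = \min_{\overline B} \kappa$. Theorem \ref{th_stab} says that (\ref{holder}) holds for all $\alpha < \kappa_B$, with a constant that depends on $b$ and $V$ only through their bounds. Theorem \ref{th_sharp} says that, for $b=0$ and all $V$ in a residual set of smooth real potentials, (\ref{holder}) fails for all $\alpha > \kappa_B$. In particular, $\kappa_B$ is the supremum of the exponents that are valid for all small smooth potentials. It does not depend on $T$, $T_1$ or $T_2$. Theorem \ref{th_fem} and Corollary \ref{cor_lower} translate these results into convergence rates.

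We treat at the same time the \emph{stationary case}, in which $t$, $\p_t$ and the time intervals are deleted throughout. Both theorems then hold with the minimum in (\ref{bellman}) restricted to $e \perp \nu$. For $d=2$ the restricted equation is $\Delta \kappa = 0$, so the result extends the two-constants theorem of complex analysis to higher dimensions and to parabolic equations.

Two questions are left open. We do not treat the endpoint $\alpha = \kappa_B$. Also, Theorem \ref{th_sharp} says nothing about a prescribed potential. For $b=0$ and $V=0$, Theorem \ref{th_stab} is optimal in the radial examples of Section \ref{sec_ex}, but we do not decide whether this operator admits a larger exponent in other geometries.

Let us turn to the earlier literature. H\"older estimates for elliptic and parabolic continuation problems are surveyed in \cite{ARRV, Vessella}. They are usually proved with one convenient Carleman weight, or by iterating an inequality along a chain of balls, and this gives an exponent without showing that it is the best one. Optimal exponents are classical for holomorphic functions \cite{Nevanlinna}, and they are known for harmonic functions on concentric balls \cite{KM}. For harmonic functions on general domains, Zahariuta \cite{Zahariuta} studied an extremal function defined through the harmonic functions themselves. We are not aware of an earlier description of the optimal exponent by a differential equation in the stationary case with $d \ge 3$, or in the parabolic case with $d \ge 2$.

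On the numerical side, a high order method for (\ref{problem}) is analyzed in \cite{BDE}, and least squares methods for general conditionally stable problems in \cite{DMS}. Their rates inherit the exponent of the continuous estimate. The closest work to ours is that of Burman, Nechita and Oksanen \cite{BNO}. For the Laplace equation on concentric balls, where the optimal exponent is explicit, they show that it limits the accuracy of every method, and they construct a method attaining it. Carleman estimates can also be obtained for the discrete schemes themselves, see \cite{LW} for finite elements.

Our proof compares two classes of weights. A Carleman estimate shows that the exponential growth profile of any sequence of solutions is a viscosity subsolution of a nonlinear equation. Conversely, any function that is supported from below by strict subsolutions is nearly the growth profile of real solutions, once the potential is slightly changed. A comparison principle shows that the two classes have the same upper envelope.

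The local ingredients are classical. The Carleman estimate is that of H\"ormander \cite[Ch.~28]{Hormander} and Isakov \cite{Isakov}. The local approximate solutions are those of the theory of non-solvability \cite[Ch.~26]{Hormander}, and we patch their phases in the manner of Richberg \cite{Richberg}. Absorbing the error into a potential is the device behind the counterexamples of Alinhac \cite{Alinhac} and Meshkov \cite{Meshkov}. The comparison argument follows Barles and Busca \cite{BB}.

\section{Dirichlet problem for the exponent}

It is convenient to work with $-\kappa$. For $p \ne 0$, let $\Sigma(p)$ be the unit sphere of $\R^d$ in the parabolic case, and the set of unit vectors orthogonal to $p$ in the stationary case. For a symmetric matrix $X$ define
\[
G(p,X) = \frac{X(p,p)}{|p|^2} + \max_{e \in \Sigma(p)} X(e,e),
\]
and write $G[\chi] = G(\nabla \chi, D^2 \chi)$. The function $G$ is continuous for $p \neq 0$ and increasing in $X$, and the equation in (\ref{bellman}) reads $G[-\kappa] = 0$. If $g' > 0$ and $g'' \ge 0$, then
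\begin{equation}\label{convexify}
G[g(\chi)] \ge g'(\chi)\, G[\chi] + g''(\chi) |\nabla \chi|^2.
\end{equation}
Moreover, in both cases,
\begin{equation}\label{radial}
G[-|x|^{-1}] < 0, \quad G[|x|^{-1}] > 0, \quad G[\log |x|] = 0, \quad G[-\log |x|] \ge 0.
\end{equation}

A bounded upper semicontinuous function $\phi$ on an open set is a \emph{subsolution} if $G[\chi](x) \ge 0$ whenever $\chi$ is smooth, $\phi - \chi$ has a local maximum at $x$, and $\nabla \chi(x) \ne 0$. A bounded lower semicontinuous function is a \emph{supersolution} if the same holds with local minima and $G[\chi](x) \le 0$. Nothing is required at critical points of $\chi$. We refer to \cite{CIL} for the standard tools of viscosity theory.

\begin{lemma}\label{lem_smp}
A subsolution that attains its maximum on a connected open set is constant there. The same holds for a supersolution that attains its minimum.
\end{lemma}
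\begin{proof}
Let $\phi$ be a non-constant subsolution with maximum $M$. There are $y$ and $r'>r>0$ such that the closed ball of radius $r'$ about $y$ lies in the set, $\phi < M$ for $|x-y| < r$, and $\phi(x_0) = M$ at a point with $|x_0 - y| = r$. Let $\chi = M + \e(r^{-1} - |x-y|^{-1})$. For small $\e > 0$, the function $\phi - \chi$ is negative on the boundary of the annulus $r/2 < |x-y| < r'$, and it vanishes at $x_0$. Hence it has an interior maximum, which contradicts the first inequality in (\ref{radial}). For supersolutions we use the second inequality in the same way.
\end{proof}

\begin{proposition}\label{prop_comp}
Let $W$ be bounded and open. Let $\phi$ and $-\psi$ be bounded and upper semicontinuous on $\overline W$, and suppose that $\phi$ is a subsolution and $\psi$ a supersolution in $W$. If $\phi \le \psi$ on $\p W$, then $\phi \le \psi$ in $W$.
\end{proposition}
\begin{proof}
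Suppose that $\phi - \psi$ is positive somewhere. As $G$ does not depend on $x$, the sup-convolutions of $\phi$ are subsolutions and the inf-convolutions of $\psi$ are supersolutions, away from $\p W$. Passing to these and shrinking $W$, we may assume that $\phi$ is a semiconvex subsolution and $\psi$ a semiconcave supersolution near $\overline W$, and that the maximum of $\phi - \psi$ over $\overline W$ is not attained on $\p W$. For small $y \in \R^d$ set
\[
M(y) = \max_{x \in \overline W} \left( \phi(x+y) - \psi(x) \right).
\]
All the maximum points lie in $W$. At each of them both functions are differentiable, and their gradients agree. We distinguish two cases.

Suppose first that for some small $y$ the common gradient is non-zero at every maximum point. Translating $\phi$, we may take $y=0$. Let $g(s) = s + \e s^2$, and let $x_\e$ be a maximum point of $g(\phi) - \psi$. As $\e \to 0$, these points accumulate at maximum points of $\phi - \psi$. The gradient of a semiconcave function is continuous on the set where it exists, so we can fix a small $\e > 0$ with $x_\e \in W$ and $p = \nabla \psi(x_\e) \ne 0$.

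We apply the theorems of Alexandrov and Jensen \cite[Th.~A.2 and Lem.~A.3]{CIL} to the semiconvex function $g(\phi) - \psi - |x - x_\e|^4$. They give points converging to $x_\e$ at which $\phi$ and $\psi$ are twice differentiable and
\[
-C \le D^2 g(\phi) \le D^2 \psi + o(1) \le C.
\]
Along a subsequence the two Hessians converge to matrices $X \le Y$, and both gradients converge to $p$. Now (\ref{convexify}) gives $G(p,X) > 0$, while $G(p,Y) \le 0$. This is a contradiction.

Suppose next that for every small $y$ there is a maximum point $x_y$ with vanishing gradient. By semiconvexity,
\[
M(y') \ge \phi(x_y + y') - \psi(x_y) \ge M(y) - C |y' - y|^2.
\]
Exchanging $y$ and $y'$, we see that $M$ is constant near the origin. Let $x_0$ be any maximum point of $\phi - \psi$. Then $\phi(x_0 + y) - \psi(x_0)$ and $\phi(x_0) - \psi(x_0 - y)$ are at most $M(0)$ for small $y$. Thus $\phi$ has a local maximum and $\psi$ a local minimum at $x_0$, and by Lemma \ref{lem_smp} both are constant near $x_0$. The set of maximum points is therefore open, compact and non-empty, which is impossible.
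\end{proof}

We say that $\phi \in C(\overline \Omega)$ is \emph{admissible} if for each $x_0 \in \overline \Omega$ there is a smooth function $\chi$ such that
\begin{equation}\label{adm}
\chi \le \phi \ \text{ near $x_0$ in $\overline \Omega$}, \quad
\chi(x_0) = \phi(x_0), \quad \nabla \chi(x_0) \ne 0, \quad G[\chi](x_0) > 0.
\end{equation}
Admissible functions are subsolutions in $\Omega$, and the maximum of two of them is admissible. Let $\F$ be the set of admissible $\phi$ satisfying $\phi \le 0$ on $\overline \Omega$ and $\phi \le -1$ on $\overline \omega$.

\begin{proposition}\label{prop_kappa}
There is a unique $\kappa \in C(\overline \Omega)$ such that $\kappa = 1$ on $\overline \omega$, $\kappa = 0$ on $\p \Omega$, and $-\kappa$ is a subsolution and a supersolution in $\Omega \setminus \overline \omega$. It satisfies $0 < \kappa \le 1$ in $\Omega$, and it has the following properties.
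\begin{enumerate}
\item[(i)] If $\phi \le 0$ is a subsolution in $\Omega$ and $\phi \le -1$ on $\omega$, then $\phi \le -\kappa$.
\item[(ii)] $-\kappa = \sup_{\phi \in \F} \phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Uniqueness follows from Proposition \ref{prop_comp}. Let $\psi$ be the supremum of $\F$. It is lower semicontinuous and non-positive. For large $C$ and all $\e > 0$ the function $-1 + \e(e^{x_1} - C)$ is in $\F$. Hence $\psi \ge -1$, with equality on $\overline \omega$.

Let $R = \dist(\omega, \p\Omega)$ and $x_0 \in \p \Omega$. As $\p \Omega$ is Lipschitz, for each small $r$ there is a closed ball of radius $r$ outside $\overline \Omega$ whose centre $y$ satisfies $|x_0 - y| \le Cr$. Set
\[
\ell(x) = -\frac{\log(|x-y|/r)}{\log(R/r)}.
\]
By (\ref{convexify}) and (\ref{radial}), the function $\ell + \e \ell^2 - \e \max_{\overline \Omega} \ell^2$ is in $\F$ for small $\e > 0$. Thus $\psi(x_0) \ge -\log C / \log(R/r)$, and letting $r \to 0$ gives $\psi = 0$ on $\p \Omega$.

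We show next that $\psi$ is a supersolution in $\Omega \setminus \overline \omega$. Otherwise there is a smooth $\chi$ touching $\psi$ from below at a point $x_0$ of this set, with $\nabla \chi(x_0) \ne 0$ and $G[\chi](x_0) > 0$. As $\chi \le 0$ near $x_0$ and $x_0$ is not a critical point, $\chi(x_0) < 0$. Consider $\tilde \chi = \chi - |x-x_0|^4 + \e$ on a small closed ball $U$ about $x_0$. For small $\e>0$ we have $\tilde \chi < 0$, $\nabla \tilde \chi \ne 0$ and $G[\tilde \chi] > 0$ on $U$, and $\tilde \chi < \psi$ on $\p U$. Since $\F$ is closed under maxima and $\p U$ is compact, some $\phi \in \F$ exceeds $\tilde \chi$ on $\p U$. Replacing $\phi$ by $\max(\phi, \tilde \chi)$ in $U$ gives an element of $\F$ that exceeds $\psi$ at $x_0$, a contradiction.

Now let $\phi$ be as in (i), and let $x_0 \in \p \omega$. For each small $r$ there is a closed ball of radius $r$ in $\omega$ whose centre $y$ satisfies $|x_0 - y| \le Cr$. Comparing $\phi$ with an affine function of $\log|x-y|$ in the annulus $r < |x-y| < R/2$, we get
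\[
\phi(x_0) \le -1 + \frac{\log C}{\log(R/2r)}.
\]
Hence $\phi \le -1$ on $\overline \omega$. We extend $\phi$ by zero to $\p \Omega$, and Proposition \ref{prop_comp} in $\Omega \setminus \overline \omega$ gives $\phi \le \psi$.

The upper semicontinuous envelope $\psi^*$ of $\psi$ is a subsolution in $\Omega$, see \cite[Lem.~4.2]{CIL}. By what we just proved, $\psi^* \le \psi$ in $\Omega$. So $\psi$ is continuous on $\overline \Omega$ and a subsolution in $\Omega$, and we take $\kappa = -\psi$. Finally, $\kappa > 0$ in $\Omega$ by Lemma \ref{lem_smp}.
\end{proof}

\section{Conditional stability estimates}

We write $P_0 = \p_t - \Delta$. The gradient and the Hessian are always taken in $x$. The Carleman estimate below is known, and we include the short proof to show how $G$ arises.

\begin{lemma}\label{lem_carleman}
Let $\chi(x)$ and $\beta(t)$ be smooth, and suppose that $\nabla \chi(x_0) \ne 0$ and $G[\chi](x_0) < 0$. Let $\varphi = -\chi - \beta$ and $t_0 \in \R$. Then $(t_0,x_0)$ has a neighbourhood $U$ such that, for large $N$ and all real $w \in C_0^\infty(U)$,
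\[
N^3 \norm{e^{N\varphi} w}^2 + N \norm{e^{N\varphi} \nabla w}^2 \le C \norm{e^{N\varphi} P_0 w}^2,
\]
where $\norm{\cdot}$ is the norm of $L^2(U)$.
\end{lemma}
\begin{proof}
The hypothesis says that $D^2 \varphi(\nu,\nu) + D^2\varphi(e,e) > 0$ at $x_0$, for $\nu = \nabla \varphi / |\nabla \varphi|$ and all $e \in \Sigma(\nu)$. Hence there are $m \in \R$, $\e > 0$ and $K \ge 0$ such that near $x_0$, for all $\xi \in \R^d$,
\[
D^2 \varphi(\nabla \varphi, \nabla \varphi) \ge (\e - m) |\nabla \varphi|^2,
\qquad
D^2 \varphi(\xi,\xi) + K (\nabla \varphi \cdot \xi)^2 \ge (\e + m) |\xi|^2.
\]
In the parabolic case $K = 0$. Let $v = e^{N\varphi} w$. Then $e^{N\varphi} P_0 w = Sv + Av$, with the symmetric and antisymmetric operators
\[
S = -\Delta - N^2 |\nabla \varphi|^2 - N \p_t \varphi,
\qquad
A = \p_t + 2N \nabla \varphi \cdot \nabla + N \Delta \varphi.
\]
Integrating by parts,
\begin{align*}
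2(Sv,Av) &= \int 4N D^2\varphi(\nabla v, \nabla v) + \left( 4N^3 D^2 \varphi(\nabla \varphi, \nabla \varphi) + N \p_t^2 \varphi - N \Delta^2 \varphi \right) v^2
\\
&\ge 4\e N \left( \norm{\nabla v}^2 + N^2 \norm{v \nabla \varphi}^2 \right) + 4mN (Sv,v)
\\
&\quad - 4KN \norm{\nabla \varphi \cdot \nabla v}^2 - C N^2 \norm{v}^2.
\end{align*}
We have $4N|m(Sv,v)| \le \norm{Sv}^2 + CN^2 \norm{v}^2$. In the stationary case we have also $2N \norm{\nabla \varphi \cdot \nabla v} \le \norm{Av} + CN \norm{v}$. The claim follows by adding $\norm{Sv}^2 + \norm{Av}^2$ and taking $N$ large.
\end{proof}

\begin{theorem}\label{th_stab}
Let $0 < T_1 < T_2 < T$, let $B$ be open and non-empty with $\overline B \subset \Omega$, and let $0 < \alpha < \kappa_B$ and $\Lambda > 0$. Then there is $C > 0$ such that (\ref{holder}) holds for all measurable $b$ and $V$ with $|b|, |V| \le \Lambda$, and all $u$ in $L^2(0,T;H^1(\Omega)) \cap H^1(0,T;H^{-1}(\Omega))$.
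\end{theorem}
\begin{proof}
Suppose not. Then there are operators $P_n$ of this form and real functions $u_n$ such that, with $\D$ defined using $P_n$,
\[
\norm{u_n}_{L^2(Q)} + \D(u_n) = 1,
\qquad
A_n := \norm{u_n}_{L^2(T_1,T_2;H^1(B))} > n \D(u_n)^\alpha.
\]
By the Caccioppoli inequality $A_n$ is bounded. Define $N_n$ by $e^{-\alpha N_n} = A_n / n$. Then
\begin{equation}\label{seq}
N_n \to \infty, \qquad \D(u_n) \le e^{-N_n}, \qquad A_n \ge e^{-\alpha N_n}.
\end{equation}

For a set $E$ with compact closure in $Q$, and a continuous function $\varphi$, write
\[
\gamma(E, \varphi) = \limsup_{n \to \infty} \frac 1 {N_n} \log \norm{e^{N_n \varphi} (|u_n| + |\nabla u_n|)}_{L^2(E)}.
\]
The growth profile of the sequence is
\[
\Gamma(z) = \max \Big\{ -1,\ \inf_{U} \gamma(U,0) \Big\}, \qquad z \in Q,
\]
where $U$ runs over the neighbourhoods of $z$. It is upper semicontinuous. The Caccioppoli inequality gives $\Gamma \le 0$ in $Q$ and $\Gamma = -1$ in $(0,T) \times \omega$. A finite covering shows that
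\begin{equation}\label{up}
\gamma(E,\varphi) \le \max_E (\Gamma + \varphi) \quad \text{if $E$ is compact},
\end{equation}
and directly from the definition,
\begin{equation}\label{down}
\gamma(U,\varphi) \ge \Gamma(z) + \varphi(z) \quad \text{if $U$ is a neighbourhood of $z$ and $\Gamma(z) > -1$}.
\end{equation}

Choose a smooth $\beta \ge 0$ that vanishes on $[T_1,T_2]$ and equals $2$ near $0$ and $T$, and set
\[
\phi(x) = \max_{0 < t < T} \left( \Gamma(t,x) - \beta(t) \right).
\]
In the stationary case simply $\phi = \Gamma$. The maximum is attained in a fixed compact subinterval, so $\phi$ is upper semicontinuous. Also $-1 \le \phi \le 0$, and $\phi = -1$ on $\omega$.

We claim that $\phi$ is a subsolution in $\Omega$. If not, there is a smooth $\chi$ such that $\phi - \chi$ has a strict local maximum, equal to zero, at a point $x_0$ where $\nabla \chi \ne 0$ and $G[\chi] < 0$. Here $\phi(x_0) > -1$, since otherwise $\chi$ would have a local minimum at $x_0$. Let $t_0$ attain the maximum defining $\phi(x_0)$, and write
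\[
z_0 = (t_0,x_0), \qquad \varphi(t,x) = -\chi(x) - \beta(t) - (t-t_0)^2.
\]
Then $\Gamma(z_0) > -1$, and $\Gamma + \varphi$ has a strict local maximum, equal to zero, at $z_0$.

Let $U$ be a small cylinder about $z_0$ on which Lemma \ref{lem_carleman} applies to $\varphi$. Let $w_n$ solve $P_n w_n = P_n u_n$ in $U$ with zero initial and boundary data. In the stationary case we take $U$ so small that these problems are uniformly coercive. By (\ref{seq}), both $w_n$ and $\nabla w_n$ are $O(e^{-N_n})$ in $L^2(U)$. Hence, inside $U$, the bounds (\ref{up}) and (\ref{down}) remain true with $u_n$ replaced by $v_n = u_n - w_n$.

Let $\theta \in C_0^\infty(U)$ equal one in a neighbourhood $U'$ of $z_0$, and let $E = \supp \theta \setminus U'$. Since $P_n v_n = 0$, interior regularity and density allow us to apply Lemma \ref{lem_carleman} to $\theta v_n$, with $N = N_n$. For large $n$ the lower order terms are absorbed by the left-hand side, and we obtain
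\[
\norm{e^{N_n \varphi} (|v_n| + |\nabla v_n|)}_{L^2(U')} \le C \norm{e^{N_n \varphi} (|v_n| + |\nabla v_n|)}_{L^2(E)}.
\]
Now (\ref{down}) and (\ref{up}) give $0 \le \max_E (\Gamma + \varphi) < 0$. This contradiction proves the claim.

By Proposition \ref{prop_kappa} (i), $\phi \le -\kappa$. Thus $\Gamma \le -\kappa_B$ on $[T_1,T_2] \times \overline B$, and (\ref{up}) yields $\limsup N_n^{-1} \log A_n \le -\kappa_B < -\alpha$. This contradicts (\ref{seq}).
\end{proof}

\section{Optimality of the exponent}

In this section $b = 0$. We begin with the local phases. The dot product of complex vectors is bilinear.

\begin{lemma}\label{lem_phase}
Let $\chi$ be smooth, and suppose that $\nabla \chi(x_0) \ne 0$ and $G[\chi](x_0) > 0$. Then there are $\sigma \in \R$, $c > 0$ and a complex valued analytic function $\Phi$ near $x_0$ such that
\[
\nabla \Phi \cdot \nabla \Phi = i\sigma, \quad \Im \nabla \Phi \ne 0, \quad
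\Phi(x_0) = \chi(x_0), \quad \Re \Phi \le \chi - c|x-x_0|^2.
\]
In the stationary case $\sigma = 0$.
\end{lemma}
\begin{proof}
Let $p = \nabla \chi(x_0)$ and $X = D^2 \chi(x_0)$. There is $\xi \in |p| \Sigma(p)$ with $X(p,p) + X(\xi,\xi) > 0$. As the inequality is strict and $d \ge 2$, we may assume that $\xi$ is not parallel to $p$. The vector $\zeta = p + i\xi$ satisfies $\zeta \cdot \zeta = i\sigma$ with $\sigma = 2 p \cdot \xi$.

Choose $c > 0$ so that $Y = X - 4cI$ satisfies $Y(p,p) + Y(\xi,\xi) = 0$. This identity is the compatibility condition for the existence of a real symmetric matrix $Z$ with
\[
Z\xi = Yp, \qquad Zp = -Y\xi.
\]
Then $(Y + iZ)\zeta = 0$. Writing $y = x - x_0$, set
\[
\Phi_0 = \chi(x_0) + \zeta \cdot y + \tfrac 12 (Y+iZ)(y,y).
\]
Since $\zeta \cdot p \ne 0$, the Cauchy--Kovalevskaya theorem gives a solution of $\nabla \Phi \cdot \nabla \Phi = i\sigma$ with $\nabla \Phi(x_0) = \zeta$ and $\Phi = \Phi_0$ on the hyperplane $p \cdot y = 0$. The Hessian of $\Phi - \Phi_0$ at $x_0$ vanishes as a bilinear form on this hyperplane, and it annihilates the transversal vector $\zeta$. So it is zero, and $\Re \Phi = \chi - 2c|y|^2 + O(|y|^3)$.
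\end{proof}

\begin{proposition}\label{prop_constr}
Let $\phi$ be admissible, let $V_0$ be a real polynomial in $(t,x)$, and let $k \in \N$ and $\e > 0$. For large $N$ there are real functions $V_N \in C^\infty(\R^{1+d})$ and $u_N \in C_0^\infty(\R^{1+d})$ such that
\[
(P_0 + V_N) u_N = 0 \quad \text{in } Q, \qquad \lim_{N \to \infty} \norm{V_N - V_0}_{C^k(\R^{1+d})} = 0.
\]
Moreover, for any multi-index $\beta$ and any neighbourhood $U \subset Q$ of a point $(t_0,x_0)$, it holds for large $N$ that
\begin{equation}\label{profile}
|\p^\beta u_N| \le e^{N(\phi + \e)} \quad \text{on } \overline Q,
\qquad
\norm{u_N}_{L^2(U)} \ge e^{N \phi(x_0)}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1. Local approximate solutions.}
Fix $K = 2k+1$. For $x_0 \in \overline \Omega$, take $\chi$ as in (\ref{adm}) and $\Phi$, $\sigma$ as in Lemma \ref{lem_phase}. Let $\mathcal T = 2 \nabla \Phi \cdot \nabla + \Delta \Phi$. Using the Cauchy--Kovalevskaya theorem, we solve near $x_0$ the transport equations
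\[
\mathcal T a_0 = 0, \quad a_0(x_0) = 1, \qquad \mathcal T a_{l+1} = (P_0 + V_0) a_l, \quad l = 0,\dots,K-1.
\]
Here $a_0$ depends only on $x$, and each $a_l$ is a polynomial in $t$ with analytic coefficients. Then
\begin{equation}\label{wkb}
(P_0 + V_0) \Big( e^{iN^2 \sigma t + N \Phi} \sum_{l=0}^K N^{-l} a_l \Big) = N^{-K} e^{iN^2 \sigma t + N \Phi} (P_0 + V_0) a_K.
\end{equation}
Choose a closed ball $U_{x_0}$ about $x_0$, so small that all of this holds in a neighbourhood of it, that $a_0 \ne 0$ there, and that $\chi \le \phi$ on $U_{x_0} \cap \overline \Omega$. After adding a small positive constant to $\Phi$, we have at the points of $\overline \Omega$
\[
\Re \Phi > \phi \ \text{ near } x_0, \qquad
\Re \Phi < \phi \ \text{ on } \p U_{x_0}, \qquad
\Re \Phi < \phi + \e \ \text{ on } U_{x_0}.
\]

\emph{Step 2. Patching.}
By compactness, we can select finitely many of these balls $U_j$, with phases $\Phi_j$, frequencies $\sigma_j$ and amplitudes $a_{jl}$, so that
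\[
\rho(x) = \max \{ \Re \Phi_j(x) ;\ x \in U_j \}
\]
is defined on $\overline \Omega$ and satisfies $\phi < \rho < \phi + \e$ there. These strict inequalities survive the addition of small real constants to the phases. By Sard's theorem we may therefore assume that, for $j \ne j'$ and $x \in U_j \cap U_{j'}$,
\begin{equation}\label{sard}
\Re \Phi_j(x) = \Re \Phi_{j'}(x) \quad \text{implies} \quad \Re \nabla \Phi_j(x) \ne \Re \nabla \Phi_{j'}(x).
\end{equation}

We have $\Re \Phi_j < \rho$ on $\p U_j \cap \overline \Omega$. By continuity of the phases, there are an open set $\Omega' \supset \overline \Omega$ and $c > 0$ such that $\rho$ is defined on $\Omega'$, and $\Re \Phi_j \le \rho - c$ at the points of $U_j \cap \Omega'$ within distance $c$ of $\p U_j$. In particular, $\rho$ is locally the maximum of a fixed finite family of analytic functions, so it is locally Lipschitz in $\Omega'$. Let $\theta_j$ be smooth, supported in the interior of $U_j$, and equal to one at the points of $U_j$ at distance at least $c/2$ from $\p U_j$. Define
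\[
v = \Re \sum_j \theta_j e^{iN^2 \sigma_j t + N \Phi_j} \sum_{l=0}^K N^{-l} a_{jl},
\qquad
a = \Big( \sum_j \theta_j^2 e^{2N \Re \Phi_j} \Big)^{1/2}.
\]

We call products of $N^{-2} \p_t$ and $N^{-1} \p_{x_i}$ \emph{scaled derivatives}. We write $g = \O(N^{-r})$ if $g$ and each of its scaled derivatives are bounded by $C N^{-r} e^{N\rho}$, locally uniformly in $\R \times \Omega'$. The terms in which a derivative falls on $\theta_j$ are exponentially smaller than $e^{N\rho}$. Hence (\ref{wkb}) gives
\[
v = \O(1), \qquad f := (P_0 + V_0) v = \O(N^{-K}).
\]
Also $e^{N\rho} \le a \le C e^{N\rho}$ in $\Omega'$, and the scaled derivatives of $v/a$ are locally bounded, uniformly in $N$.

\emph{Step 3. The set where $v$ is small.}
Let $N \to \infty$ along a sequence, and let $(t_N,x_N)$ converge to $(t_*,x_*) \in \R \times \Omega'$. Let $J$ be the set of indices with $x_* \in U_j$ and $\Re \Phi_j(x_*) = \rho(x_*)$, and write $\zeta_j = \nabla \Phi_j(x_*)$. Along a subsequence, locally uniformly in $(s,y)$,
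\begin{equation}\label{blowup}
e^{-N\rho(x_N)} v(t_N + N^{-2} s, x_N + N^{-1} y) \to \Re \sum_{j \in J} c_j e^{i\sigma_j s + \zeta_j \cdot y}.
\end{equation}
The constants $c_j$ are not all zero, since $\rho(x_N)$ is attained by an index in $J$ and $a_{j0}(x_*) \ne 0$. The vectors $\zeta_j$ and $\overline \zeta_j$, $j \in J$, are all distinct, by (\ref{sard}) and $\Im \zeta_j \ne 0$. So the limit is a real analytic function that does not vanish identically, and its zero set has measure zero.

It follows, arguing by contradiction, that for each $R > 0$ and each compact $E \subset \R \times \Omega'$,
\begin{equation}\label{thin}
\lim_{\eta \to 0} \limsup_{N \to \infty} \sup_{(t,x) \in E}
\Big| \Big\{ |(s,y)| \le R ;\ \frac{|v|}{a}(t + N^{-2} s, x + N^{-1} y) \le 2\eta \Big\} \Big| = 0.
\end{equation}

\emph{Step 4. Moving the error away from the zeros of $v$.}
Choose $\theta, \theta' \in C_0^\infty(\R \times \Omega')$ with values in $[0,1]$, such that $\theta' = 1$ near $\overline Q$ and $\theta = 1$ near $\supp \theta'$. Let $\lambda \in C_0^\infty((-2,2))$ take values in $[0,1]$ and equal one on $[-1,1]$, and set
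\[
m = \theta\, \lambda\Big( \frac{v}{\eta a} \Big),
\]
with $\eta > 0$ to be chosen. Shrinking $\Omega'$ if necessary, we extend $\rho$ to a function on $\R^d$ with Lipschitz constant $L$. Let $\mu = 2L^2 + 1$, and let
\[
\mathcal E(s,y) = (4\pi s)^{-d/2} e^{-\mu s - |y|^2/4s}, \quad s > 0,
\]
extended by zero, be the fundamental solution of $P_0 + \mu$. In the stationary case we use its integral over $s$ instead. The function $e^{L|y|} \mathcal E$ is integrable, and
\[
(P_0 + \mu N^2)^{-1} g(t,x) = N^{-2} \int \mathcal E(s,y)\, g(t - N^{-2} s, x - N^{-1} y)\, ds\, dy.
\]
Hence this operator has norm $O(N^{-2})$ on the space of continuous functions with finite norm $\sup e^{-N\rho} |g|$. On that space we consider the equation
\begin{equation}\label{fixed}
w = (P_0 + \mu N^2)^{-1} \left( \mu N^2 m w - \theta V_0 w - \theta f \right).
\end{equation}
The operator $w \mapsto (P_0 + \mu N^2)^{-1} (\mu N^2 m w)$ has norm at most
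\[
\mu \sup_{(t,x)} \int e^{L|y|} \mathcal E(s,y)\, m(t - N^{-2} s, x - N^{-1} y)\, ds\, dy.
\]
We approximate $e^{L|y|} \mathcal E$ in $L^1$ by a bounded function of compact support. Then (\ref{thin}) allows us to fix $\eta$ so that this norm is at most $1/2$ for all large $N$. The term with $V_0$ contributes $O(N^{-2})$ to the operator norm. So (\ref{fixed}) has a real solution with $|w| \le C N^{-K-2} e^{N\rho}$.

In the variables $(N^2 t, Nx)$, the differential equation for $w$ has coefficients with uniformly bounded derivatives, and $e^{N\rho}$ varies by a bounded factor on unit balls. Interior estimates on such balls give $w = \O(N^{-K-2})$.

\emph{Step 5. The potential.}
Let $u = v + w$. Where $\theta = 1$, equation (\ref{fixed}) reads
\[
(P_0 + V_0) u = -\mu N^2 (1-m) w.
\]
On the support of $\theta'(1-m)$ we have $|v| \ge \eta a$, and hence $|u| \ge \eta a/2$ for large $N$. Therefore
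\[
V_N = V_0 + \mu N^2 \theta' (1-m) \frac w u
\]
is smooth and real, and $u_N = \theta u$ satisfies $(P_0 + V_N) u_N = 0$ in $Q$. The scaled derivatives of $V_N - V_0$ are $O(N^{-K})$, so its $C^k$ norm is $O(N^{2k-K}) = O(N^{-1})$.

The first bound in (\ref{profile}) follows from $u = \O(1)$ and $\rho < \phi + \e$. For the second one, we use (\ref{blowup}) with $(t_N,x_N) = (t_0,x_0)$. It shows that $\norm{u}_{L^2(U)} \ge N^{-C} e^{N\rho(x_0)}$ for large $N$, and $\rho(x_0) > \phi(x_0)$.
\end{proof}

We can now prove the converse of Theorem \ref{th_stab}. The space $C^\infty(\R^{1+d})$ of real functions carries its usual Fr\'echet topology, and $\norm{u}_{C^n}$ denotes the maximum on $\overline Q$ of the absolute values of the derivatives of order at most $n$.

\begin{theorem}\label{th_sharp}
There is a dense $G_\delta$ set $\mathcal V \subset C^\infty(\R^{1+d})$ with the following property. Let $V \in \mathcal V$, let $0 < T_1 < T_2 < T$, let $B$ be open and non-empty with $\overline B \subset \Omega$, and let $\alpha > \kappa_B$. Then for each $n \in \N$ there is a real smooth function $u_n$ satisfying $\p_t u_n - \Delta u_n + V u_n = 0$ in $Q$ and
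\[
\norm{u_n}_{C^n} < 1, \qquad \norm{u_n}_{L^2((T_1,T_2) \times B)} > n \norm{u_n}_\omega^\alpha.
\]
\end{theorem}
\begin{proof}
Let $U \subset Q$ be a ball with rational radius and rational centre $(t_0,x_0)$, let $\alpha' > \kappa(x_0)$ be rational, and let $n \in \N$. Denote by $\mathcal V(U,\alpha',n)$ the set of potentials $V$ for which some real $u \in C_0^\infty(\R^{1+d})$ satisfies $(P_0 + V) u = 0$ in $Q$ and
\begin{equation}\label{open}
\norm{u}_{C^n} < 1, \qquad \norm{u}_\omega < 1, \qquad \norm{u}_{L^2(U)} > n \norm{u}_\omega^{\alpha'}.
\end{equation}

This set is open. Indeed, given such $V$ and $u$, and $V'$ close to $V$, we solve $(P_0 + V') w = (V - V') u$ with zero initial and boundary data on a cylinder over a ball, containing $\overline Q$ in its interior. In the stationary case we choose the ball so that zero is not a Dirichlet eigenvalue of $-\Delta + V$. This is possible since the eigenvalues are strictly decreasing functions of the radius. Then $\norm{w}_{C^n} \to 0$ as $V' \to V$, and $u + w$, cut off away from $\overline Q$, satisfies (\ref{open}).

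The set is also dense. By Proposition \ref{prop_kappa} (ii), there are $\phi \in \F$ and $\e > 0$ with $\phi(x_0) - 2\e > -\alpha'$. Given a polynomial $V_0$ and $k \in \N$, let $V_N$ and $u_N$ be as in Proposition \ref{prop_constr}, and set $u = e^{-2\e N} u_N$. For large $N$,
\[
\norm{u}_{C^n} \le e^{-\e N}, \qquad \norm{u}_\omega \le e^{-N}, \qquad \norm{u}_{L^2(U)} \ge e^{N(\phi(x_0) - 2\e)} > n e^{-\alpha' N}.
\]
So $V_N \in \mathcal V(U,\alpha',n)$. As $k$ is arbitrary and the polynomials are dense, the density follows.

Let $\mathcal V$ be the intersection of these countably many sets. It is dense by Baire's theorem. If $\alpha > \kappa_B$, then by continuity of $\kappa$ we can choose $U \subset (T_1,T_2) \times B$ and $\alpha'$ with $\kappa(x_0) < \alpha' < \alpha$, and (\ref{open}) gives the claim.
\end{proof}

\section{Discrete optimization problem and a priori error estimates}

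Theorem \ref{th_stab} can be inserted in any error analysis that is based on (\ref{holder}). To make the resulting rate concrete, we consider a fully discrete version of the stabilized method of \cite{BO}, with a penalty on the time derivative in the spirit of \cite{BIO}. The argument follows these works and \cite{DMS}, and the new point is the value of the exponent.

Let $\Omega$ be polyhedral, $b = 0$, and $V$ smooth. Let $X_h$ be the space of continuous piecewise affine functions on a quasi-uniform triangulation with mesh size $h$, and divide $(0,T)$ into steps of length $\tau$. The trial space $Y$ consists of the continuous piecewise affine functions of time with values in $X_h$. The test space $Z$ consists of the piecewise constant functions of time with values in $X_h \cap H_0^1(\Omega)$. Let $(\cdot,\cdot)$ and $\norm{\cdot}$ be the inner product and norm of $L^2(Q)$, write $\e = h + \tau$, and define
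\[
s(v) = \int_0^T \sum_F h \norm{[\p_n v]}_{L^2(F)}^2 dt + \e^2 \norm{v}_{H^1(0,T;H^1(\Omega))}^2.
\]
Here $F$ runs over the interior faces, and $[\p_n v]$ is the jump of the normal derivative. Consider on $Y \times Z$ the Lagrangian
\[
\mathcal L(v,z) = \tfrac 12 \norm{v - q}_\omega^2 + \tfrac 12 s(v) + \pair{Pv - f, z} - \tfrac 12 \norm{\nabla z}^2.
\]
It has a unique critical point. Eliminating $z$, we see that its first component $u_h$ minimizes the strictly convex functional
\[
J(v) = \norm{v - q}_\omega^2 + s(v) + \sup_{0 \ne z \in Z} \frac{\pair{Pv - f, z}^2}{\norm{\nabla z}^2}.
\]

\begin{theorem}\label{th_fem}
Let $T_1$, $T_2$, $B$ and $\alpha < \kappa_B$ be as in Theorem \ref{th_stab}. Let $u \in H^2(0,T;H^2(\Omega))$, and denote the norm of this space by $\norm{\cdot}_*$. Suppose that $f = Pu$ and $\norm{q - u}_\omega \le \delta$. Then
\[
\norm{u - u_h}_{L^2(T_1,T_2;H^1(B))} \le C (h + \tau)^\alpha \left( \norm{u}_* + \frac{\delta}{h + \tau} \right).
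\]
\end{theorem}
\begin{proof}
Write $M = \norm{u}_* + \delta/\e$, and let $\pi_h$ be the Scott--Zhang interpolator \cite{SZ}. Let $v \in Y$ interpolate $\pi_h u$ at the time nodes. The standard approximation estimates give
\[
\norm{u - v}_{H^1(0,T;L^2(\Omega))} + \norm{\nabla (u - v)} + s(v)^{1/2} \le C \e \norm{u}_*,
\]
see \cite[Lem.~2]{BO} for the jumps. Hence $J(u_h) \le J(v) \le C \e^2 M^2$. In particular,
\[
\norm{u - u_h}_\omega \le C \e M, \qquad \norm{u_h}_{H^1(0,T;H^1(\Omega))} \le C M.
\]

It remains to bound the residual $r = P u_h - f$. Let $w \in L^2(0,T;H_0^1(\Omega))$, denote averages over the time steps by a bar, and set $z = \pi_h \overline w \in Z$. The function $g = V u_h - f$ is bounded by $CM$ in $H^1(0,T;L^2(\Omega))$. As $\p_t u_h$ is constant on each time step,
\[
\pair{r, w - \overline w} = (\nabla (u_h - \overline{u_h}), \nabla w) + (g - \overline g, w) \le C \tau M \norm{\nabla w}.
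\]
Integrating by parts on each element and using the trace inequality,
\begin{align*}
\pair{r, \overline w - z} &= (\p_t u_h + g, \overline w - z) + \int_0^T \sum_F \int_F [\p_n u_h] (\overline w - z)
\\
&\le C \left( hM + s(u_h)^{1/2} \right) \norm{\nabla w}.
\end{align*}
Finally, $\pair{r,z} \le C J(u_h)^{1/2} \norm{\nabla w}$. Thus $\D(u - u_h) \le C \e M$ and $\norm{u - u_h} \le CM$, and Theorem \ref{th_stab} gives the claim.
\end{proof}

\subsection{Optimality with respect to perturbations in data}

For solutions with $\norm{u}_*$ bounded, the choice $h + \tau \sim \delta$ gives an error $O(\delta^\alpha)$ for every $\alpha < \kappa_B$. For a generic potential this order cannot be improved by any method, linear or not, even if the solution is known to be very smooth.

\begin{corollary}\label{cor_lower}
Let $V \in \mathcal V$, $\alpha > \kappa_B$ and $k \in \N$. There are no maps $\mathcal R_\delta$, $0 < \delta < 1$, and constant $C$ such that
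\[
\norm{u - \mathcal R_\delta(q)}_{L^2((T_1,T_2) \times B)} \le C \delta^\alpha
\]
whenever $Pu = 0$, $\norm{u}_{C^k} \le 1$ and $\norm{q - u}_\omega \le \delta$.
\end{corollary}
\begin{proof}
Let $u_n$ be as in Theorem \ref{th_sharp}, and set $\delta_n = \norm{u_n}_\omega$. Then $\delta_n \to 0$, and $\delta_n > 0$ by Theorem \ref{th_stab}. The data $q = 0$ is consistent with both $u_n$ and $-u_n$ at the noise level $\delta_n$. For one of the two, the error exceeds $n \delta_n^\alpha$.
\end{proof}

\section{Examples}\label{sec_ex}

In this section $\kappa$ denotes the parabolic exponent and $\kappa^s$ the stationary one. A function that is admissible in the stationary sense is admissible in the parabolic sense. Hence $\kappa \le \kappa^s$, by Proposition \ref{prop_kappa} (ii).

\subsection{Radial geometries}

If $\omega$ and $\Omega$ are the balls of radii $r$ and $R$ about the origin, then by (\ref{radial})
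\[
\kappa(x) = \kappa^s(x) = \frac{\log (R/|x|)}{\log (R/r)}, \qquad r \le |x| \le R.
\]
So for outward continuation the heat equation has the exponent of Hadamard's three circles theorem. The solutions $\Re (x_1 + i x_2)^n$ show that, when $B$ is a concentric ball, this is optimal also for $V = 0$.

Inward continuation behaves differently. Let $\Omega = \{r_0 < |x| < r_3\}$ and $\omega = \{r_1 < |x| < r_2\}$, where $0 < r_0 < r_1 < r_2 < r_3$. For $r_0 < |x| < r_1$, direct substitution gives
\[
\kappa(x) = \frac{|x| - r_0}{r_1 - r_0} < \frac{\log(|x|/r_0)}{\log(r_1/r_0)} = \kappa^s(x).
\]
The worst solutions now oscillate in time. For $d = 3$ and $V = 0$, the linear exponent is attained by the real parts of $|x|^{-1} e^{2iN^2 t - (1+i) N |x|}$.

\subsection{Comparison with the harmonic measure}

Let $d = 2$, and suppose that $\Omega \setminus \overline \omega$ is connected. Then $\kappa^s$ is the harmonic measure of $\p \omega$ in this set. We claim that $\kappa$ and $\kappa^s$ coincide only if $\omega$ and $\Omega$ are concentric discs.

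Indeed, let $g = \p_{x_1} \kappa^s - i \p_{x_2} \kappa^s$, which is holomorphic in $z = x_1 + i x_2$. The eigenvalues of $D^2 \kappa^s$ are $\pm |g'|$, and $D^2 \kappa^s(\nu,\nu) = |g|^2 \Re (g'/g^2)$. If $\kappa^s$ solves (\ref{bellman}), then $g'/g^2$ is real, and hence constant. So $\kappa^s$ is an affine function of $x$ or of $\log |z - z_0|$, and the boundary conditions give the claim. In every other such geometry, and for a generic potential, the time dependent problem is strictly less stable than the stationary one on some open set $B$.

\subsection{The final time}

The restriction $T_2 < T$ in Theorem \ref{th_stab} is necessary. Let $\omega$, $B$ and $\Omega$ be concentric balls of radii $r < r' < R$, and let $u$ be the heat kernel with pole at $(T - s, y)$, where $|y| > R$. It is bounded on $Q$, uniformly as $s \to 0$. Up to powers of $s$, its size is $e^{-(|y| - r)^2/4s}$ on $(0,T) \times \omega$ and $e^{-(|y| - r')^2/4s}$ on $(T_1,T) \times B$. Letting $s \to 0$ and then $|y| \to R$, we see that (\ref{holder}) with $T_2 = T$ requires
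\[
\alpha \le \Big( \frac{R - r'}{R - r} \Big)^2.
\]
This is smaller than $\kappa_B$ when $r'$ is close to $R$.

\end{document}
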